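\documentclass{amsproc}
\usepackage{amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\sH}{{\mathsf H}}
\newcommand{\wt}{\widetilde}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\iindex}{index}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}

\numberwithin{equation}{section}
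\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The Witten index on manifolds with corners]{The Witten index and the Atiyah--Patodi--Singer theorem on manifolds with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Atiyah--Patodi--Singer theorem for non-Fredholm Dirac operators on manifolds with corners, where the boundary operator may have continuous spectrum through zero. The Witten index exists, and it counts the solutions of the Dirac equation: a rapidly decreasing solution has weight $1$, and every other solution of polynomial growth has weight $1/2$. For corners of codimension at most three there are no spectral assumptions. In higher codimension we exclude only one borderline type of zero energy resonance.
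\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Consider the operator $D_A=d/dx+A(x)$, where $A(x)$ is a path of self-adjoint operators with limits $A^\pm$ at $\pm\infty$. When $D_A$ is not Fredholm, the usual substitute for its index is the Witten index \cite{BGGSS}, the limit of $\Tr(e^{-tD_A^*D_A}-e^{-tD_AD_A^*})$ as $t\to\infty$. Pushnitski \cite{Push} found an identity which expresses this trace through the spectral shift function $\xi$ of the pair $A^+$, $A^-$, whatever their spectra are. His trace class hypothesis has since been relaxed considerably \cite{GLMST,CLPS,RS26}, and the Witten index is known to be $\frac12(\xi(+0)+\xi(-0))$ whenever these one-sided values exist \cite{CGPST,CLPS}.

This work points to an index theorem of Atiyah--Patodi--Singer type \cite{APS} in which the operator on the cross-section has continuous spectrum through zero. The trace identities leave open two parts of such a theorem. Does the limit $t\to\infty$ exist? If it does, how is it related to the solutions of the equation $Du=0$?

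We address these questions for manifolds with corners. Such a manifold is completed by attaching a half-cylinder to each boundary hypersurface. On each half-cylinder the Dirac operator has the form $d/dx+A$, but the cross-section is again a completed manifold with corners, so it is not compact.

Index formulas in arbitrary codimension are known in the Fredholm case, where the operators on all boundary faces are invertible or have been made so by a perturbation \cite{LM,Loya,Bunke}. The non-Fredholm results known to us concern codimension two. M\"uller \cite{Mueller} proved an $L^2$-index theorem when the operator on the corner is invertible; this is the closest earlier result. Hassell, Mazzeo and Melrose \cite{HMM} obtained a signature formula by rounding off the corner, and Salomonsen \cite{Sal} treated the corner as a wedge singularity. For related complete metrics, Kottke and Rochon \cite{KR} developed a Fredholm theory with polynomial weights, under spectral conditions on the model operators. Below we remove M\"uller's assumption, settle codimension three, and treat all higher codimensions under a non-resonance condition.

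\subsection{Notation}
Let $X$ be a compact oriented even-dimensional Riemannian manifold with corners, whose boundary is a union of embedded, possibly disconnected, hypersurfaces $X_1,\dots,X_N$. For $I\subset\{1,\dots,N\}$, the face $X_I=\bigcap_{j\in I}X_j$ is empty or has codimension $\abs I$; we set $X_\emptyset=X$. Let $D$ be the Dirac operator of a graded Hermitian Clifford module $E=E^+\oplus E^-$ with a Clifford connection. We assume that all data are products in compatible collars $X_I\times(-\e,0]^I$. They then extend to the complete manifold
$$
M=\bigcup_I X_I\times[0,\infty)^I .
$$
Let $x_j$ be the $j$th cylindrical coordinate, extended by zero to $M$, and put $x=(x_1,\dots,x_N)$ and $r=\abs x$. The set where $x_j>0$ for all $j\in I$ is $M_I\times(0,\infty)^I$, where $M_I$ is the completion of $X_I$. On this set
\begin{equation}
D=\sum_{j\in I}c_j\partial_j+D_I .
\label{a1}
\end{equation}
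The $c_j$ are odd skew-adjoint unitaries which anticommute with each other and with $D_I$. The operator $D_I$ on $M_I$ is a graded Dirac operator with the same product structure. All these manifolds have bounded geometry, so $D$ is self-adjoint and $\Dom D^k$ is the Sobolev space $H^k$.

Fix a smooth non-decreasing function $\varrho$ of $r$, equal to $1$ for $r\le\frac12$ and to $r$ for $r\ge2$. For $R\ge1$ and $\gamma\in\R$ put
$$
\abs u_{k,R}^2=\sum_{i=0}^kR^{2i}\norm{D^iu}^2,
\qquad
\norm u_{k,\gamma}^2=\sum_{i=0}^k\norm{\varrho^{\,i-\gamma}D^iu}^2 .
$$
Let $\cW^k_\gamma$ be the space defined by the second norm, and let $D_\gamma$ denote $D:\cW^1_\gamma\to\cW^0_{\gamma-1}$. A set written as a subscript of $\norm\cdot$ means the $L^2$ norm over that set. An \emph{$R$-box} is the preimage under $x$ of a cube of side $R$. Superscripts $\pm$ refer to the grading, $\str$ and $\Str$ are supertraces, $S_p$ are the Schatten classes, and $K$ stands for various constants.

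\subsection{The Witten index and the eta invariant}
On the $j$th half-cylinder $D^+=c_j(\partial_j+A_j)$, where $A_j$ is the restriction of $-c_jD_j$ to $E^+$. Let $A=\bigoplus_jA_j$, and set
$$
W(t)=\int_M\str e^{-tD^2}(y,y)\,dy,
\qquad
\Tr Ae^{-tA^2}=\sum_j\int_{M_j}\tr\,(A_je^{-tA_j^2})(y,y)\,dy .
$$
These operators need not be of trace class, but the integrals converge absolutely, and
\begin{equation}
W'(t)=(4\pi t)^{-1/2}\Tr Ae^{-tA^2},
\qquad
W(+0)=\int_X\alpha_D .
\label{a2}
\end{equation}
Here $\alpha_D$ is the Atiyah--Singer index density. Formula \eqref{a2} is the geometric counterpart of Pushnitski's identity. It is standard (see \cite{Melrose,Mueller}), and we recall its proof in Section~\ref{sec.b}. The Witten index is $W(\infty)$, and the eta invariant is the improper integral
$$
\eta(A)=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}\Tr Ae^{-tA^2}\,dt ,
$$
provided that they exist.

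\subsection{Main result}
Define the \emph{order} of a solution of $Du=0$ as the infimum of those $\gamma$ for which $\varrho^{-\gamma}u\in L^2$. Rapidly decreasing solutions have order $-\infty$. Let $\cP_{\le d}$ and $\cP_{<d}$ be the spaces of solutions of order $\le d$ and $<d$, and put
$$
h^\pm_{-\infty}=\dim\cP^\pm_{\le-\infty},
\qquad
h_d^\pm=\dim\bigl(\cP^\pm_{\le d}/\cP^\pm_{<d}\bigr)\quad(d\in\R),
\qquad
n_d=h_d^+-h_d^- .
$$
A \emph{critical resonance} is a solution of order $0$ which is not in $L^2$. The same definitions apply to each $D_I$. Our only spectral hypothesis is
\begin{equation}
\text{no operator $D_I$ with $\abs I\ge2$ has a critical resonance.}
\tag{R}
\end{equation}
Any face may carry $L^2$ solutions and resonances of other orders.

\emph{Condition} (R) \emph{always holds if the corners of $X$ have codimension at most three.} Indeed, each $M_I$ with $\abs I\ge2$ is then compact or has cylindrical ends with compact cross-section. By separation of variables, a solution of order $<\frac12$ on such a manifold decays exponentially. More generally, (R) holds whenever the operators $D_I$ with $\abs I\ge4$ have no $L^2$ kernel; see Section~\ref{sec.d3}.

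\begin{theorem}\label{thm.a1}
Let $X$ have corners of codimension at most three or, more generally, assume {\rm(R)}. Then each space $\cP_{\le d}$ is finite dimensional; in particular, so is the $L^2$ kernel of $D$. The Witten index and the eta invariant exist, and
\begin{equation}
n_{-\infty}+\frac12\lim_{q\uparrow1}\sum_{d\in\R}n_d\,q^d
\;=\;W(\infty)\;=\;\int_X\alpha_D+\frac12\,\eta(A).
\label{a3}
\end{equation}
Here the series converges absolutely for $0<q<1$, and the limit exists.
\end{theorem}

The left side of \eqref{a3} is the mean of two indices of $D^+$: the index on rapidly decreasing sections, and the Abel-summed index on sections of polynomial growth.

If $X$ has no corners, the only finite order is $\frac12$, and \eqref{a3} is the $L^2$ form of the Atiyah--Patodi--Singer theorem. The sign of $\eta$ reflects our use of outward coordinates. With corners, the series is in general infinite. For example, let $X$ be a square carrying a magnetic field of flux $2\pi\Phi$, so that $M=\R^2$. The solutions of the two parities have orders $k-\Phi$ and $k+\Phi$, $k\ge1$. The left side of \eqref{a3} is then $\Phi$, in agreement with \cite{BGGSS}.

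The proof produces a graded self-adjoint operator $B=B^+\oplus B^-$ with discrete spectrum, which we call the \emph{link operator}. It is built from the low energy limits of the boundary operators $D_j$. It turns \eqref{a3} into a formula for a Fredholm index.

\begin{corollary}\label{cr.a2}
Under the same hypothesis, $D_\gamma$ is Fredholm if $\frac12-\gamma\notin\spec B$. The limit $\eta(B^+)=\lim_{q\uparrow1}\Tr(\sign(B^+)q^{\abs{B^+}})$ exists, and for small $\e>0$
\begin{equation}
\iindex D^+_{1/2-\e}=\int_X\alpha_D+\frac{\eta(A)+\eta(B^+)-\dim\Ker B^+}2 .
\label{a4}
\end{equation}
\end{corollary}

In M\"uller's setting $N=2$, the new terms are explicit. Let $\Lambda_j\subset\Ker D_{12}$ be the space of limiting values of the bounded solutions of $D_ju=0$, and let $J=c_1c_2$ act on $(\Ker D_{12})^+$. Then $\Lambda_j^+$ is the graph of a unitary map $U_j:\Ker(J-i)\to\Ker(J+i)$, the scattering matrix of $A_j$ at zero energy.

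\begin{corollary}\label{cr.a3}
Let $N=2$, and let $e^{i\theta_k}$, $-\pi<\theta_k\le\pi$, be the eigenvalues of $-iU_1^{-1}U_2$. Then \eqref{a4} holds with
$$
\eta(B^+)=\frac1\pi\sum_{\theta_k\ne\pi}\theta_k,
\qquad
\dim\Ker B^+=\dim\Ker_{L^2}A+\#\{k:\theta_k=\pi\}.
$$
\end{corollary}

We do not know whether (R) can be dropped in codimension four and higher.

\subsection{The strategy of the proof}
We make the spectrum discrete by adding a weak harmonic potential. Put
$$
\sH_R=R^2D^2+R^{-2}r^2 .
$$
Theorem~\ref{thm.a1} and Corollary~\ref{cr.a2} are deduced in Section~\ref{sec.b} from the following statement.

\begin{proposition}\label{p1}
Assume {\rm(R)}.

{\rm(i)} There are $p,K<\infty$ such that, for all $R\ge1$ and all $R$-boxes $Q$,
\begin{equation}
\norm{1_Q(1+R^2D^2)^{-1/2}}_{S_p}\le K .
\tag{A}
\end{equation}

{\rm(ii)} There is a graded self-adjoint operator $B$ with discrete spectrum such that $D_\gamma$ is Fredholm for $\frac12-\gamma\notin\spec B$. For these $\gamma$ one has $\iindex D_\gamma^+=\dim\cP^+_{\le\gamma}-\dim\cP^-_{\le1-\gamma}$. For all $d\in\R$,
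\begin{equation}
\dim\Ker(B^\pm-\tfrac12+d)=h^\pm_d+h^\mp_{1-d}.
\label{a5}
\end{equation}

{\rm(iii)} In each parity, the $k$th eigenvalue of $\sH_R$ has a limit in $[0,\infty]$ as $R\to\infty$. The limit $0$ occurs $\dim\cP^\pm_{\le0}$ times in parity $\pm$. The other finite limits form sequences $2d,2d+2,2d+4,\dots$ of alternating parity, with $d>0$. The number of sequences starting at $2d$ in parity $\pm$ is $h_d^\pm$ if $d<1$, and $h_d^\pm+h^\mp_{1-d}$ if $d\ge1$.
\end{proposition}

We prove Proposition~\ref{p1} by induction over the faces, without constructing a parametrix. The induction carries two inequalities. One is (A). The other bounds, at low energy, an explicit form which measures the failure of scale invariance. In Section~\ref{sec.c} we show that if both hold on the hypersurfaces, then $D$ looks at large scales like an operator on an exact cone. In Section~\ref{sec.d} we use this to recover both inequalities on $M$.

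The use of the oscillator to analyse a scale invariant supersymmetric system comes from conformal quantum mechanics \cite{AFF,FR}. The appearance of the eta invariant of a link goes back to Cheeger \cite{Cheeger}, and our treatment of weighted spaces is modelled on \cite{LMcO}.

\section{Proofs}\label{sec.b}

\subsection{Trace class estimates}
For $0\le\beta\le1$ let $\sH_{R,\beta}=R^2D^2+\beta^2R^{-2}r^2$.

\begin{lemma}\label{l.b1}
Assume {\rm(A)}. There are $a,c>0$ such that the $n$th eigenvalue of $1+\sH_R$ is at least $cn^a$ for all $R\ge1$. Moreover,
\begin{equation}
\lim_{\beta\to+0}\ \sup_{R\ge1}\ \bigl|\Str e^{-\sH_{R,\beta}}-W(R^2)\bigr|=0 .
\label{b1}
\end{equation}
\end{lemma}

\begin{proof}
1. Write $\sH=\sH_{R,\beta}$. Since $\sH\ge R^2D^2$, the bound (A) holds with $\sH$ in place of $R^2D^2$. For $L\ge1$, the operator $1_{r\le LR}(1+\sH_R)^{-1/2}$ has $S_p$ norm at most $KL^N$, and $1_{r>LR}(1+\sH_R)^{-1/2}$ has norm at most $1/L$. So the $n$th singular value of $(1+\sH_R)^{-1/2}$ is at most $L^{-1}+KL^Nn^{-1/p}$. Taking $L$ to be a small power of $n$ proves the first claim.

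2. Let $1_k$, $k\in\Z_+^N$, be the indicator of the box $x\in R(k+[0,1)^N)$. Finite propagation speed and the formula $(1+\sH)^{-1}=\int_0^\infty e^{-t}\cos(t\sqrt\sH)\,dt$ show that $1_k(1+\sH)^{-1}1_l$ has norm at most $Ke^{-\abs{k-l}}$. Its $S_p$ norm is bounded, so its $S_{2p}$ norm is at most $Ke^{-\abs{k-l}/2}$. We may take $p$ to be an integer. H\"older's inequality then gives
\begin{equation}
\norm{1_k(1+\sH)^{-2p}}_{S_1}\le K,
\label{b2}
\end{equation}
uniformly in $k$, $R$ and $\beta$.

3. Let $\ell=k_j\ge1$ be the largest coordinate of $k$. Split $e^{-\lambda^2}=\varphi_\ell(\lambda)+\psi_\ell(\lambda)$ into even Schwartz functions, with $\widehat\varphi_\ell$ supported in $(-\ell,\ell)$ and $\psi_\ell=O(\ell^{-\infty})$ in every Schwartz seminorm. A wave starting in the $k$th box stays in the region $x_j>0$ for times less than $\ell$, and there $c_j$ commutes with $\sH$. Hence $1_k\varphi_\ell(\sqrt\sH)1_k$ commutes with an odd unitary and has zero supertrace. By \eqref{b2},
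\begin{equation}
\abs{\Str(1_ke^{-\sH}1_k)}\le K(1+\abs k)^{-N-1}.
\label{b3}
\end{equation}

4. For fixed $k$, Duhamel's formula reads
$$
1_k(e^{-R^2D^2}-e^{-\sH})1_k=\beta^2\int_0^11_ke^{-(1-t)\sH}(r/R)^2e^{-tR^2D^2}1_k\,dt .
$$
Of the two exponentials, the one with the longer time is bounded in $S_1$ after multiplication by $1_k$, by \eqref{b2}. The other absorbs $(r/R)^2$ by Gaussian off-diagonal decay. So the trace norm is at most $K_k\beta^2$, uniformly in $R$. Together with \eqref{b3}, this proves \eqref{b1}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.a1}}
1. We first recall the proof of \eqref{a2}. On the full cylinder $M_j\times\R$, the local supertrace of $e^{-tD^2}$ vanishes, because $c_j$ commutes with $D^2$. On $M_{jk}\times\R$, the local trace of $A_je^{-tA_j^2}$ vanishes, because $A_j$ anticommutes with each of the maps $u(x_k)\mapsto c_jc_ku(2a-x_k)$. By finite propagation speed, the densities defining $W(t)$ and $\Tr Ae^{-tA^2}$ therefore have Gaussian decay at infinity, uniformly for bounded $t$. The local index theorem \cite{BGV} now gives the value of $W(+0)$.

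For $\phi\in C_0^\infty(M)$, cyclicity of the trace gives
$$
\frac d{dt}\Str(\phi e^{-tD^2})=\frac12\Str([D,\phi]De^{-tD^2}).
$$
Take $\phi=\prod_j\chi(x_j-L)$, where $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. On $M_j\times\R$, the local supertrace of $c_jDe^{-tD^2}$ is $-2(4\pi t)^{-1/2}$ times the local trace of $A_je^{-tA_j^2}$. Letting $L\to\infty$, we obtain \eqref{a2}.

2. The spaces $\cP_{\le d}$ are finite dimensional by Proposition~\ref{p1}(ii). Let $q=e^{-2\beta}$, and note that $\sH_{R,\beta}=\beta\sH_{R/\sqrt\beta}$. By Proposition~\ref{p1}(iii) and the eigenvalue bound of Lemma~\ref{l.b1}, the series $\sum_d(h_d^++h_d^-)q^d$ converges. For the same reason, $\Str e^{-\sH_{R,\beta}}$ tends as $R\to\infty$ to
$$
Z(q)=n_{-\infty}+\sum_{d\le0}n_d+\frac1{1+q}\Bigl(\sum_{d>0}n_dq^d-\sum_{d\le0}n_dq^{1-d}\Bigr).
$$
All sums here are over real $d$, and those over $d\le0$ are finite.

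3. The convergence in \eqref{b1} is uniform in $R$, so the limits in $R$ and $\beta$ can be interchanged. Thus $W(\infty)$ and $\lim_{q\uparrow1}Z(q)$ both exist and are equal. Clearly
$$
Z(q)-n_{-\infty}-\frac1{1+q}\sum_{d\in\R}n_dq^d\to0,\qquad q\uparrow1 .
$$
This gives the first equality in \eqref{a3}. Integrating \eqref{a2} gives the existence of $\eta(A)$ and the second equality.
\qed

\subsection{Proof of Corollary~\ref{cr.a2}}
By \eqref{a5},
$$
\Tr(\sign(B^+)q^{\abs{B^+}})=\sum_{d<1/2}n_dq^{1/2-d}-\sum_{d>1/2}n_dq^{d-1/2}.
$$
By Theorem~\ref{thm.a1}, the limit $\eta(B^+)$ exists and
$$
W(\infty)+\tfrac12\eta(B^+)=n_{-\infty}+\sum_{d<1/2}n_d+\tfrac12n_{1/2}.
$$
On the other hand, $\iindex D^+_{1/2-\e}=n_{-\infty}+\sum_{d<1/2}n_d-h^-_{1/2}$ and $\dim\Ker B^+=h^+_{1/2}+h^-_{1/2}$. This proves \eqref{a4}.
\qed

\section{Scaling argument}\label{sec.c}

In this section and the next we use only the product structure \eqref{a1}, so all statements apply to every $M_I$ as well as to $M$. We fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We write $\chi_R=\chi(r/R)$ and $\Omega_R=\{R\le r\le2R\}$.

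\subsection{The defect of scale invariance}
Put
$$
C=\sum_jx_jc_j,\qquad \sigma=C/r\quad(r>0),\qquad G=\sum_j\bigl(x_j\partial_j+\tfrac121_{x_j>0}\bigr).
$$
Then $C$ is Lipschitz, and \eqref{a1} gives
\begin{equation}
\sigma^*=-\sigma,\qquad\sigma^2=-1,\qquad[D,f(r)]=f'(r)\sigma,\qquad DC+CD=-2G .
\label{c1}
\end{equation}
On the $j$th half-cylinder $D^2=-\partial_j^2+D_j^2$. So if $g$ is a Lipschitz function which vanishes where $x_j=0$, then $\norm{\partial_j(gu)}\le\norm{D(gu)}$, and therefore
\begin{equation}
\norm{g\,\partial_ju}\le\norm{gDu}+2\norm{\,\abs{\nabla g}\,u}.
\label{c2}
\end{equation}
Taking $g=x_j$, we get for compactly supported $u\in H^1$
\begin{equation}
\norm{Gu}+\norm{DCu}\le K(\norm u+\norm{rDu}).
\label{c3}
\end{equation}

Next, let $f$ be a function on $\R^N$ which is even in each variable and bounded with all its derivatives. Then $[D^2,f(x)]=-\sum_j1_{x_j>0}(2(\partial_jf)\partial_j+\partial_j^2f)$. By \eqref{c2}, multiplication by $f(x/R)$ is bounded in the norms $\abs\cdot_{k,R}$, $k\le2$, uniformly in $R\ge1$. Only the values of $u$, $Du$ and $D^2u$ on the support of $f(x/R)$ enter the bound. We use such cut-offs without further comment.

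Let $D'=D-\sum_j1_{x_j>0}c_j\partial_j$ be the part of $D$ along the fibres of $x$, and define
$$
T(u,v)=\ip{D'u}v+\ip u{D'v}.
$$
Since $D'$ commutes with functions of $x$, we have $T(fu,v)=T(u,fv)$ for real $f=f(x)$. If $u,v\in H^1_{\rm loc}$ and one of them has compact support, then
\begin{equation}
T(u,v)=\ip{DCu}{Dv}+\ip{Du}{DCv}+2\ip{Du}v .
\label{c4}
\end{equation}
To see this, note that $D_j^2$ commutes with $x_jc_j$. So the contribution of $x_jc_j$ to the first two terms is
$$
\ip{\partial_j(x_jc_ju)}{\partial_jv}+\ip{\partial_ju}{\partial_j(x_jc_jv)}
=-\ip{1_{x_j>0}c_j\partial_ju}v-\ip u{1_{x_j>0}c_j\partial_jv}.
$$

Our second inductive inequality is
\begin{equation}
\abs{T(u,v)}\le KR^{-1}\tau(R)\,\abs u_{2,R}\abs v_{2,R},\qquad u,v\in H^2,\quad R\ge1 .
\tag{B}
\end{equation}
We speak of a \emph{power rate} if $\tau(R)=R^{-\delta}$ with $0<\delta\le\frac12$, and of the \emph{logarithmic rate} if $\tau(R)=(1+\log R)^{-3/2}$. The former implies the latter. On a compact manifold $T(u,v)=2\ip{Du}v$, and (A) and (B) with a power rate follow from ellipticity.

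\emph{For the rest of this section we assume that every $D_j$ satisfies {\rm(A)} and {\rm(B)}, with one of these two rates $\tau$.}

\begin{lemma}\label{l.c1}
On $M$, the bound {\rm(A)} holds with $Q\cap\{r\ge R\}$ in place of $Q$, and {\rm(B)} holds if $u$ is supported in $\{r\ge R\}$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be a smooth even function, equal to $0$ near zero and to $\pi/2$ on $[N^{-1/2},\infty)$. Put $f_j=\sin\vartheta(x_j/R)\prod_{k<j}\cos\vartheta(x_k/R)$. Then $\sum f_j^2=1$ on $\{r\ge R\}$, and $f_j$ is supported in $\{x_j>0\}$. So it suffices to prove both bounds on $M_j\times\R$.

There $T$ is the integral over $x_j$ of the corresponding form for $D_j$, and $\norm{D_j^iu}\le\norm{D^iu}$. This gives (B). Further, $Q$ is the product of a box $Q'$ and an interval $\Delta$, and the operator in (A) is
$$
1_{Q'}(1+R^2D_j^2)^{-1/4}\otimes1_\Delta(1-R^2\partial_j^2)^{-1/4}
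$$
times a contraction. If $p>1$ is an exponent in (A) for $D_j$, both factors are uniformly bounded in $S_{2p}$.
\end{proof}

\subsection{The limit operator}
Fix a sequence $R_n\to\infty$ and a free ultrafilter; limits in $n$ are taken along it. In the Hilbert space ultrapower of $L^2(M)$, let $\cD$ consist of the classes of sequences $(u_n)$ such that $\abs{u_n}_{1,R_n}$ is bounded and $u_n$ is supported in $\{r\le KR_n\}$ for some $K$. Let $\cH$ be the closure of $\cD$.

The operators $x_j/R_n$ and, by \eqref{c3}, $C/R_n$ preserve $\cD$. We denote the induced operators by $x_j$ and $C$, and again put $r=\abs x$. Supports in $\cH$ refer to the joint spectral measure of the $x_j$. By finite propagation speed, the groups $e^{itR_nD}$ preserve $\cD$ and have uniformly Lipschitz orbits on it. They induce a strongly continuous unitary group $e^{it\bD}$ on $\cH$. We need two facts.

(a) If $(u_n)$ is as in the definition of $\cD$, its class $u$ lies in $\Dom\bD$, and $\bD u$ is the orthogonal projection of $(R_nDu_n)$ onto $\cH$. Indeed, the orbit of $u$ is Lipschitz. For another such sequence $(v_n)$, the functions $\ip{e^{itR_nD}u_n}{v_n}$ have bounded second derivatives, so their first derivatives converge.

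(b) Every $u\in\Dom\bD$ of bounded support lies in $\cD$, and has a representative for which $(R_nDu_n)$ represents $\bD u$. Indeed, take $u_n=\chi_{KR_n}(R_nD+i)^{-1}w_n$ with $K$ large, where $(w_n)$ represents $(\bD+i)u$.

Write $\cH=\cH_0\oplus\cH'$ with $\cH_0=\Ker r$. Let $\cD'$ be the set of elements of $\cD$ supported away from $r=0$; it is dense in $\cH'$. By \eqref{c3}, $\sigma$ induces a unitary operator on $\cH'$ which preserves $\cD'$. By (a) and (b), the first three relations \eqref{c1} and the bound for $DCu$ in \eqref{c3} pass to $\bD$. On $\cH'$ we put $s=\log r$.

\begin{lemma}\label{l.c2}
One can identify $\cH'$ with $L^2(\R,ds;\cL)$, for a graded Hilbert space $\cL$, so that the closure of $r^{1/2}\bD r^{1/2}|_{\cD'}$ is
$$
\wt\bD=\sigma(\partial_s+B).
$$
Here $\sigma$ and $B$ act on $\cL$ and anticommute, and $B$ is an even self-adjoint operator with discrete spectrum.
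\end{lemma}

\begin{proof}
1. Let $\mathbf T$ be the form on $\cD'$ given by the right side of \eqref{c4} with $\bD$ in place of $D$. Suppose that $u$ and $v$ have representatives which are supported in $\{R_n/K\le r\le KR_n\}$ and bounded in $\abs\cdot_{2,R_n}$. Then $(R_nDu_n)$ and $(R_nDv_n)$ lie in $\cD$. So (a) and Lemma~\ref{l.c1} give $\mathbf T(u,v)=\lim R_nT(u_n,v_n)=0$.

A general $u\in\cD'$ is the limit in the graph norm of the elements $f(r)(1+\e\bD^2)^{-1}u$, for a suitable $f\in C_0^\infty(0,\infty)$, and these have such representatives. Hence $\mathbf T=0$ on $\cD'$.

2. If $u$ lies in the domain of $\wt\bD^*$ and $f\in C_0^\infty(\R)$, then $f(s)u\in\Dom\bD^*=\Dom\bD$, so $f(s)u\in\cD'$. Also $[\wt\bD,f(s)]=f'(s)\sigma$. Thus $f(\e s)u\to u$ in the graph norm if $f(0)=1$, and $\wt\bD$ is self-adjoint.

3. By \eqref{c1}, we have $\bD r^{1/2}u=r^{-1/2}\wt\bD u$ and $\bD Cr^{1/2}u=r^{1/2}(\wt\bD\sigma u-u)$. Therefore
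\begin{equation}
\mathbf T(r^{1/2}u,r^{1/2}v)=\ip{\wt\bD\sigma u}{\wt\bD v}+\ip{\wt\bD u}{\wt\bD\sigma v}.
\label{c5}
\end{equation}
Taking $v=\sigma u$ gives $\norm{\wt\bD\sigma u}=\norm{\wt\bD u}$ on a core. So $\sigma$ commutes with $\wt\bD^2$, and $F=-\sigma\wt\bD$ is a normal operator.

It satisfies $e^{-its}Fe^{its}=F+it$. Hence $\operatorname{Im}F$ and $s$ satisfy the Weyl relations, and $B=\operatorname{Re}F$ commutes with both. The Stone--von Neumann theorem gives $F=\partial_s+B$. The grading commutes with $s$ and $F$, while $\sigma$ commutes with $s$ and $\sigma F\sigma^{-1}=-F^*$. This gives the assertions about $\sigma$ and the grading.

Finally, $f(r)(\bD+i)^{-1}$ is compact for $f\in C_0^\infty(0,\infty)$, by Lemma~\ref{l.c1}. So $B$ has compact resolvent.
\end{proof}

\begin{lemma}\label{l.c3}
The spectrum of $B$ does not depend on the sequence $R_n$ or on the ultrafilter.
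\end{lemma}

\begin{proof}
1. On $M$, put $s=\log\varrho$, $\wt D=\varrho^{1/2}D\varrho^{1/2}$ and $\hat\sigma=[\wt D,s]=\varrho'(r)\sigma$. As above, $\wt D$ is self-adjoint. By Rellich's theorem, $\wt D^2+(s-t)^2$ has discrete spectrum; let $\mu_k(t)$ be its $k$th eigenvalue.

We claim that $\lim\mu_k(\log R_n)$ is the $k$th eigenvalue of $\wt\bD^2+s^2=-\partial_s^2+s^2+B^2$, read as $\infty$ if $\cL=0$. This follows from the min-max principle. The upper bound comes from (b). For the lower bound, orthonormal eigenfunctions with bounded eigenvalues define orthonormal elements of $\cH'$, and (a) applies to their cut-offs.

The numbers $2m+1+\nu^2$, with $m\in\Z_+$ and $\nu\in\spec B$, counted with multiplicities, determine $\spec B^2$. The spectrum of $B$ is symmetric. So it suffices to prove that each $\mu_k(t)$ has a limit in $[0,\infty]$ as $t\to\infty$.

2. The function $\mu=\mu_k$ is locally Lipschitz. For a.e.\ $t$, there is a normalized eigenfunction $\psi$ with $\mu'(t)=-2\ip{(s-t)\psi}\psi$. Put $V=\mu-(s-t)^2$. Then
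\begin{equation}
\wt D^2\psi=V\psi,\qquad\wt D^3\psi=V\wt D\psi-2(s-t)\hat\sigma\psi .
\label{c6}
\end{equation}
Suppose that $\mu(t)\le\mu_*$. Use Agmon's identity $\norm{\wt D(g\psi)}^2=\ip{Vg\psi}{g\psi}+\norm{[\wt D,g]\psi}^2$, with $g$ a truncation of $e^{2\abs{s-t}}$. Together with \eqref{c6}, it gives $\norm{e^{\abs{s-t}}\wt D^i\psi}\le K(\mu_*)$ for $i\le3$.

3. Let $\wt T(u,v)=\ip{\hat\sigma u}{\wt D^2v}+\ip{\wt D^2u}{\hat\sigma v}$. By \eqref{c6},
$$
\wt T(\psi,\wt D\psi)=-2\ip{(s-t)\hat\sigma\psi}{\hat\sigma\psi}=\mu'(t)+O(e^{-t}).
$$
The computation \eqref{c5} shows that $\wt T(u,v)=T(r^{1/2}u,r^{1/2}v)$ for sections compactly supported in $\{r>2\}$. In that region we also have $r^{3/2}D^2r^{1/2}=\wt D^2-\sigma\wt D$. Split $\psi$ and $\wt D\psi$ by a partition of unity in $s$ with unit step. Apply Lemma~\ref{l.c1} to the pieces supported in $\{r>2\}$, and the Cauchy--Schwarz inequality to the finitely many others. This gives
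$$
\abs{\mu'(t)}\le K(\mu_*)\sum_{l\ge0}\tau(e^l)e^{-\abs{l-t}}\qquad\text{whenever }\mu(t)\le\mu_* .
$$
Since $\sum\tau(e^l)<\infty$, the right side is integrable. So $\min(\mu(t),\mu_*)$ has a limit for every $\mu_*$.
\end{proof}

Put $\Sigma=\spec(\frac12-B)$ and $\cL_d=\Ker(B-\frac12+d)$. The set $\Sigma$ is discrete and invariant under $d\mapsto1-d$, and $\sigma\cL_d=\cL_{1-d}$. Away from $r=0$, the equation $\bD u=0$ reads $(\partial_s+B-\frac12)u=0$. Its homogeneous solutions are $e^{ds}\phi$ with $\phi\in\cL_d$.

\subsection{Weighted spaces}

\begin{lemma}\label{l.c4}
Let $\gamma\notin\Sigma$. There is $r_0$ such that
\begin{equation}
\norm u_{0,\gamma}\le K\norm{Du}_{0,\gamma-1}
\label{c7}
\end{equation}
for all $u\in\cW^1_\gamma$ supported in $\{r\ge r_0\}$. The operator $D_\gamma$ is Fredholm, its kernel is $\cP_{\le\gamma}$, and the annihilator of its range is $\cP_{\le1-\gamma}$. All finite orders of solutions lie in $\Sigma$. Moreover, {\rm(A)} holds on $M$.
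\end{lemma}

\begin{proof}
1. Let $F_\gamma=\varrho^{1-\gamma}D\varrho^\gamma=\wt D+(\gamma-\frac12)\hat\sigma$, and let $0<2c<\dist(\gamma,\Sigma)$. By Lemmas \ref{l.c2} and \ref{l.c3}, every limit operator $\sigma(\partial_s+B+\gamma-\frac12)$ is bounded below by $2c$. It follows that, for each $L$ and all large $t$, we have $\norm{F_\gamma v}\ge c\norm v$ for $v$ supported in $\{t\le\log r\le t+L\}$. Otherwise, a sequence of counterexamples would contradict (a).

Now use a quadratic partition of unity in $\log r$ with step of order $L$. The commutators with $F_\gamma$ are $O(1/L)$, and for large $L$ we obtain \eqref{c7}.

2. By \eqref{c7} and local ellipticity, $D_\gamma$ has closed range and finite dimensional kernel. The annihilator of its range is $\Ker D_{1-\gamma}$, so it is Fredholm. As $F_\gamma$ depends on $\gamma$ through a bounded term, the index is locally constant outside $\Sigma$. The kernel increases with $\gamma$ and the cokernel decreases. So both are locally constant, which gives the assertions about orders.

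3. Take $0<\e<1$ with $(0,\e]\cap\Sigma=\emptyset$, and apply the Fredholm property of $D_\e$ to $\chi_Ru$. We find $u^0\in\cP_{\le0}$, depending linearly on $u\in H^1$, such that
\begin{equation}
\norm{\varrho^{-\e}(u-u^0)}\le KR^{-\e}\abs u_{1,R}.
\label{c8}
\end{equation}
Consider the restriction map from $(H^1,\abs\cdot_{1,R})$ to $L^2(Q)$, where $Q$ is an $R$-box, and let $1/R\le\kappa\le1$. By \eqref{c8}, its part in $\{r\le\kappa R\}$ is within $K\kappa^\e$ of an operator of rank at most $m=\dim\cP_{\le0}$. The remaining part has $S_p$ norm at most $K\kappa^{-N}$, by Lemma~\ref{l.c1} applied to $\kappa R$-boxes. If $\kappa<1/R$, the last bound holds for the whole map, by bounded geometry.

So the singular value of number $m+n$ is at most $K\kappa^\e+K\kappa^{-N}n^{-1/p}$ for all $0<\kappa\le1$. Taking $\kappa$ to be a small negative power of $n$ proves (A) with a larger $p$.
\end{proof}

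For $\gamma\notin\Sigma$, let $\cN_\gamma$ be the space of $u\in\cW^1_\gamma$ such that $Du$ has compact support. Since $L^2_{\rm comp}$ is dense in $\cW^0_{\gamma-1}$, we have $\Ran D_\gamma+L^2_{\rm comp}=\cW^0_{\gamma-1}$. So $D:\cN_\gamma\to L^2_{\rm comp}$ has the same index as $D_\gamma$. For $\gamma<\gamma'$ outside $\Sigma$, it follows that
\begin{gather}
\dim(\cN^\pm_{\gamma'}/\cN^\pm_\gamma)=\iindex D^\pm_{\gamma'}-\iindex D^\pm_\gamma,
\label{c9}\\
u\in\cW^1_{\gamma'},\quad Du\in\cW^0_{\gamma-1}\quad\Longrightarrow\quad u\in\cN_{\gamma'}+\cW^1_\gamma .
\label{c10}
\end{gather}
In particular, for $d\in\R$ the spaces $\cN_{d\pm\e}$ do not depend on small $\e>0$. Choose a graded complement $Y_d$ of $\cP_{<d}$ in $\cP_{\le d}$. Extend it to a graded complement $V_d$ of $\cN_{d-\e}$ in $\cN_{d+\e}$, and fix a norm $\abs\cdot$ on $V_d$. By \eqref{c9}, $\dim V_d^\pm=h_d^\pm+h_{1-d}^\mp$.

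\begin{lemma}\label{l.c5}
Uniformly in $u\in V_d$, one has $\norm u_{\Omega_R}=R^{d+o(1)}\abs u$ as $R\to\infty$. For each small $\e>0$ and all large $R$,
\begin{equation}
\norm{(\varrho/R)^{-d+\e}u}_{r\le R}+\norm{(\varrho/R)^{-d-\e}u}_{r\ge R}\le K_\e\norm u_{\Omega_R}.
\label{c11}
\end{equation}
A sequence $u_n\in V_d$ with $\norm{u_n}_{\Omega_{R_n}}$ bounded represents, away from $r=0$, a solution $e^{ds}\phi$ with $\phi\in\cL_d$. Formula \eqref{a5} holds.
\end{lemma}

\begin{proof}
1. The second term in \eqref{c11} is estimated by applying \eqref{c7} to $(1-\chi_R)u$, with $\gamma=d+\e$. Applying \eqref{c7} to $(1-\chi_{r_0})\chi_Ru$, with $\gamma=d-\e$, we get
$$
\norm{\chi_Ru}_{0,d-\e}\le KR^{-d+\e}\norm u_{\Omega_R}+K\abs u .
$$
As $R\to\infty$, the left side increases to infinity, uniformly on the compact unit sphere of $V_d$. So the last term can be absorbed. This proves \eqref{c11} and the lower bound for $\norm u_{\Omega_R}$. The upper bound holds because $V_d\subset\cW^1_{d+\e}$.

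2. By \eqref{c11}, the sequence $u_n$ represents a solution $u$ with $e^{-ds-\e\abs s}u\in L^2(\R;\cL)$. Expanding in eigenvectors of $B$, we find $u=e^{ds}\phi$ with $\phi\in\cL_d$. By \eqref{c11} again, $\phi=0$ only if $\norm{u_n}_{\Omega_{R_n}}\to0$. Hence $\dim V^\pm_d\le\dim\cL^\pm_d$, and it remains to prove that $\dim V_d\ge\dim\cL_d$.

3. By duality, \eqref{c7} with the weight $1-\gamma$ shows that the equation $Dg=f$ can be solved in $\{r>r_0\}$ with $\norm g_{0,\gamma}\le K\norm f_{0,\gamma-1}$. Put
$$
w_n=\min\bigl((\varrho/R_n)^{-d+\e},(\varrho/R_n)^{-d-\e}\bigr).
$$
Split $f$ at $r=R_n$, and use $\gamma=d-\e$ for the inner part and $\gamma=d+\e$ for the outer part. We obtain a solution $g$, linear in $f$, with $\norm{w_ng}\le K\norm{w_n\varrho f}$.

Let $\kappa>0$. For $\phi\in\cL_d$, cut $e^{ds}\phi$ off outside a long interval and apply (b). This gives sections $v_n$, linear in $\phi$ and supported where $r\asymp R_n$, with
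$$
\lim\norm{w_nv_n}\ge c\norm\phi,\qquad\lim\norm{w_n\varrho Dv_n}\le\kappa\norm\phi .
$$
Here $c>0$ does not depend on $\kappa$. Solve $Dg_n=Dv_n$ as above, and put $u_n=(1-\chi_{2r_0})(v_n-g_n)\in\cN_{d+\e}$. For a suitable $n$ and all $\phi$, we have $\norm{w_ng_n}\le K\kappa\norm\phi$ and $\norm{w_nu_n}\ge(c/2-K\kappa)\norm\phi$.

If $u_n\in\cN_{d-\e}$, then \eqref{c7} with $\gamma=d-\e$ gives $\norm{w_nu_n}\le K\norm{w_ng_n}_{\Omega_{2r_0}}\le K\kappa\norm\phi$. For small $\kappa$ this forces $\phi=0$. So $\cL_d$ injects into $\cN_{d+\e}/\cN_{d-\e}$.
\end{proof}

\subsection{The limit operator at the vertex}

\begin{lemma}\label{l.c6}
One has $\cH_0\subset\Ker\bD$ and $\dim\cH_0^\pm=\dim\cP^\pm_{\le0}$. The conclusion of Proposition~\ref{p1}{\rm(iii)} holds.
\end{lemma}

\begin{proof}
1. Let $u_n\in\cP_{\le0}$ have bounded norms $\norm{u_n}_{r\le R_n}$. Then $u_n$ is bounded in the finite dimensional space $\cP_{<0}\oplus Y_0$, so its first component has uniformly small $L^2$ tails. By Lemma~\ref{l.c5}, its second component represents a function which is constant in $s$. This function is square integrable over $s<0$, so it is zero. Hence $(\chi_{R_n}u_n)$ represents an element of $\cH_0\cap\Ker\bD$, of norm $\lim\norm{u_n}_{r\le R_n}$.

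Conversely, by \eqref{c8}, the projection onto $\cH_0$ of any $(v_n)\in\cD$ is $(\chi_{R_n}v_n^0)$. This proves the first two assertions. In particular, $\cH'$ reduces $\bD$.

2. Pass from $L^2(\R,ds;\cL)$ to $L^2(\R_+,dr;\cL)$. Away from zero, $\bD=\sigma(\partial_r+B/r)$, and the homogeneous solutions become $u_\phi=r^{d-1/2}\phi$.

For $0<d<1$, let $\cL_d'\subset\cL_d$ be the graded subspace obtained from sequences $u_n\in Y_d$. Its graded dimensions are $h_d^\pm$. For $d\ge1$, let $\cL'_d=\cL_d$. We claim that
\begin{equation}
\chi u_\phi\in\Dom\bD,\qquad\bD(\chi u_\phi)=\chi'\sigma u_\phi\qquad(\phi\in\cL'_d,\ d>0).
\label{c12}
\end{equation}
If $d<1$, then by \eqref{c11} the sequence $\chi_{R_n}u_n$ lies in $\cD$ and has no component in $\cH_0$. If $d\ge1$, logarithmic cut-offs at $r=0$ approximate $\chi u_\phi$ in the graph norm. This proves \eqref{c12}.

For $0<d<1$, the symmetry of $\bD$ and \eqref{c12} give $\cL'_d\perp\sigma\cL'_{1-d}$. By \eqref{a5}, these two spaces span $\cL_d$. Therefore
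\begin{equation}
\cL=\bigoplus_{d>0}(\cL'_d\oplus\sigma\cL'_d).
\label{c13}
\end{equation}

3. For $\phi\in\cL_d'$ and $k\ge0$, put $\psi_k=e^{-r^2/2}C^ku_\phi$. By \eqref{c13} and the completeness of the Laguerre functions, these vectors span a dense subspace of $\cH'$. Since $C$ preserves $\cD$, they lie in $\Dom\bD$. A direct calculation gives
$$
\bD\psi_k=-\psi_{k+1}-m_k\psi_{k-1},
$$
where $m_k=k$ for even $k$ and $m_k=k-1+2d$ for odd $k$. As $r^2\psi_k=-\psi_{k+2}$, we get
$$
(\bD^2+r^2)\psi_k=2(d+k)\psi_k+m_km_{k-1}\psi_{k-2}.
$$
Thus the form sum $\bD^2+r^2$ on $\cH$ has exactly the eigenvalues listed in Proposition~\ref{p1}(iii).

By (a), (b) and the min-max principle, as in Lemma~\ref{l.c3}, these are the limits of the eigenvalues of $\sH_{R_n}$ in each parity. The list does not depend on the sequence or the ultrafilter, so the limits as $R\to\infty$ exist.
\end{proof}

\section{Induction over the faces}\label{sec.d}

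In Lemmas \ref{l.d1} and \ref{l.d2} we assume that every $D_j$ satisfies (A), and (B) with a power rate $R^{-\delta}$. Lemma~\ref{l.c1}, a dyadic partition of unity and ellipticity near $r=0$ then give
\begin{equation}
\abs{T(u,v)}\le K\norm u_{2,\gamma}\norm v_{2,\gamma'},\qquad\gamma+\gamma'\le1+\delta,
\label{d1}
\end{equation}
whenever $u$ or $v$ has compact support.

\subsection{Solutions are almost homogeneous}

\begin{lemma}\label{l.d1}
Let $u\in V_d$ and let $\e>0$ be small. Then $\norm u_{\Omega_R}\asymp R^d\abs u$ for large $R$, and
\begin{equation}
\abs{\ip{(G-d)u}v}\le KR^{d-\e}\abs u\,\abs v_{1,R}
\label{d2}
\end{equation}
for all $v\in H^1$ supported in $\{R/2\le r\le4R\}$.
\end{lemma}

\begin{proof}
1. Outside a compact set, $Du=0$ and $DCu=-2Gu$. Let $2\e\le\delta$. By \eqref{c4} and \eqref{d1},
$$
\abs{\ip{Gu}{Dv}}\le K\norm v_{2,1-d+\e},\qquad v\in C_0^\infty .
$$
By the Hahn--Banach theorem, there are $f_i\in\cW^0_{d-1+i-\e}$, $i=0,1,2$, such that $\ip{Gu}{Dv}=\sum_i\ip{f_i}{D^iv}$. So $w=Gu-f_1-Df_2$ satisfies $Dw=f_0$, and $w\in H^1_{\rm loc}$ by ellipticity.

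Let $\zeta_R=\zeta(r/R)$, where $\zeta\ge0$ is smooth, equal to $1$ on $[1,2]$ and supported in $[\frac12,4]$. We have
$$
\norm{\zeta_Rw}^2=\ip{\zeta_R^2w}{Gu-f_1}-\ip{D(\zeta_R^2w)}{f_2}.
$$
Hence $\norm{\zeta_Rw}\le K(\norm{Gu}+R\norm{f_0}+\norm{f_1}+R^{-1}\norm{f_2})$, with the norms on the right taken over the support of $\zeta_R$. By \eqref{c3}, this gives $w\in\cW^1_{d+\e}$. By \eqref{c10}, $w\in V_d+\cW^1_{d-\e}$.

Doing this for a basis of $V_d$, we obtain a linear map $L:V_d\to V_d$ such that \eqref{d2} holds with $L$ in place of $d$ on the left side. We shall show that $L=d$.

2. For $u,v\in V_d$, let $g_R(u,v)=\ip{\zeta_Ru}v$. For large $R$,
$$
2\ip{Gu}{\zeta_Rv}=-\ip{Cu}{D(\zeta_Rv)}=-\ip{(r\partial_r\zeta_R)u}v=R\partial_Rg_R(u,v).
$$
By step 1 and Lemma~\ref{l.c5}, therefore,
\begin{equation}
R\partial_Rg_R(u,v)=2g_R(Lu,v)+O(R^{2d-\e/2}).
\label{d3}
\end{equation}
Also $g_R(u,u)=R^{2d+o(1)}$ for $u\ne0$. If $Lu=\lambda u$ with $u\ne0$, then \eqref{d3} gives $R\partial_R\log g_R(u,u)\to2\lambda$, so $\lambda=d$.

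The left side of \eqref{d3} is Hermitian in $u$ and $v$, so $L$ is symmetric for $g_R$ up to the same error. If $u=(L-d)v$ and $(L-d)u=0$, it follows that $g_R(u,u)=O(R^{2d-\e/2})$, and hence $u=0$. So $L$ has no Jordan blocks, and $L=d$.

3. Now \eqref{d3} shows that $R^{-2d}g_R$ converges, with error $O(R^{-\e/2})$. The limit is positive definite, since $g_R(u,u)=R^{2d+o(1)}$ for $u\ne0$. By \eqref{c11}, $g_R(u,u)\asymp\norm u^2_{\Omega_R}$, which completes the proof.
\end{proof}

Let $u\in Y_d$ and $v\in Y_{d'}$. By \eqref{c4}, and since $\ip{D(\chi_R^2u)}v=0$,
\begin{equation}
T(\chi_Ru,\chi_Rv)=T(\chi_R^2u,v)=-2\ip{D(\chi_R^2u)}{(G-d')v}=O(R^{d+d'-1-\e}).
\label{d4}
\end{equation}
In the last step we used \eqref{d2} and the bound $\abs{D(\chi_R^2u)}_{1,R}=O(R^{d-1})$, which follows from \eqref{c3}. If $u$ or $v$ is instead a rapidly decreasing solution, the same expression is $O(R^{-\infty})$.

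\subsection{The inductive step}

\begin{lemma}\label{l.d2}
The operator $D$ satisfies {\rm(B)} with the logarithmic rate. If $D$ has no critical resonance, it satisfies {\rm(B)} with a power rate.
\end{lemma}

\begin{proof}
1. Let $P_R$ be the spectral projection of $D$ for the interval $[-1/R,1/R]$. It suffices to prove
\begin{equation}
R\abs{T(u,v)}\le K\tau(R)\qquad\text{for }u,v\in\Ran P_R,\quad\norm u,\norm v\le1,
\label{d5}
\end{equation}
for large $R$. Indeed, by ellipticity the left side is bounded when $R$ lies in any bounded part of $(0,\infty)$. So for $R\ge1$ and $k\ge0$, the norm of $T$ on $\Ran P_{2^{-k}R}$ is at most $K2^{3k/2}R^{-1}\tau(R)$. The component of $u\in H^2$ at energies of order $2^k/R$ has norm at most $K4^{-k}\abs u_{2,R}$, and summation gives (B).

Choose a basis $e_i$ of $\cP_{\le1}$ consisting of rapidly decreasing solutions and elements of the spaces $Y_d$. Let $d_i$ be the order of $e_i$. Fix $\e\le\delta/2$ so small that \eqref{d4} holds for this basis, and that the punctured closed $\e$-neighbourhoods of $0$, $1$ and the finite $d_i$ miss $\Sigma$. Put
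$$
\omega=R^{-\e}+R\norm{\varrho^{-\e}DP_R}.
$$

2. Let $u,v$ be as in \eqref{d5}, and put $a=\chi_Ru$ and $b=\chi_Rv$. By Lemma~\ref{l.c1}, $T(u,v)=T(a,b)+O(R^{-1-\delta})$. Since $\varrho\le2R$ on the support of $a$,
$$
\norm{Da}_{1,\e}\le K\omega/R,\qquad\norm a_{2,\e}\le K(\norm{\varrho^{-\e}u}+\omega).
$$
As $D_{1+\e}$ is Fredholm, we can write
$$
a=a_0+a_1,\qquad a_0=\sum z_ie_i,\qquad\norm{a_1}_{2,1+\e}\le K\omega/R .
$$
The coefficients $z_i$ are bounded. If $d_i>0$, use the Fredholm property of $D_\gamma$ with $\gamma=d_i-\e/4$. It shows that the distance in $\cW^0_\gamma$ from $a$ to $\cP_{<d_i}$ is at most $K\norm{Da}_{0,\gamma-1}\le KR^{-\gamma}$. The same bound then holds for the distance in $\cW^0_{1+\e}$ from $a_0$ to $\cP_{<d_i}$. Thus $\abs{z_i}\le KR^{-d_i+\e/4}$ for all finite $d_i$. Decompose $b=b_0+b_1$ in the same way.

With $\wt\chi=\chi_{2R}$, we have
$$
T(a,b)=T(\wt\chi a_0,\wt\chi b_0)+T(\wt\chi a_1,b)+T(a,\wt\chi b_1)-T(\wt\chi a_1,\wt\chi b_1).
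$$
By \eqref{d4}, the first term is $O(R^{-1-\e/2})$. To the others apply \eqref{d1} with the weights $1+\e$ and $\e$, noting that $\norm{\wt\chi b_1}_{2,\e}\le KR\norm{b_1}_{2,1+\e}$. We obtain
\begin{equation}
R\abs{T(u,v)}\le KR^{-\e/2}+K\omega\bigl(\norm{\varrho^{-\e}u}+\norm{\varrho^{-\e}v}+\omega\bigr).
\label{d6}
\end{equation}

3. By Lemma~\ref{l.d1}, the $L^2$ kernel of $D$ is $\cP_{<0}\subset\cW^1_{-\e}$, and the non-zero elements of $Y_0\subset\cW^1_\e$ are critical resonances. The $L^2$ pairing between these two spaces converges, so we may choose $Y_0$ orthogonal to $\cP_{<0}$.

Let $w\in\Ran P_R$ be orthogonal to $\cP_{<0}$, with $\norm w\le1$, and apply \eqref{c8} to $w$. Pairing with $\cP_{<0}$, we see that the component of $w^0$ in $\cP_{<0}$ is $O(R^{-\e})$. So there is $y\in Y_0$ with
\begin{equation}
\norm{\varrho^{-\e}(w-y)}\le KR^{-\e}.
\label{d7}
\end{equation}
This applies in particular to $w=RDu$. If $D$ has no critical resonance, then $y=0$ and $\omega\le KR^{-\e}$. In this case \eqref{d6} gives \eqref{d5} with a power rate.

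4. In general, $\norm y^2_{r\le R}\asymp\abs y^2\log R$ by Lemma~\ref{l.d1}. By \eqref{d7}, $\norm y_{r\le R}$ is bounded, so $\norm{\varrho^{-\e}w}\le K(\log R)^{-1/2}$.

For $w=RDu$ there is a better bound. We have $\abs{\ip w{\chi_Ry}}=R\abs{\ip u{[D,\chi_R]y}}\le K\abs y$. Also $\abs{\ip{w-y}{\chi_Ry}}\le K\abs y$ by \eqref{d7}. Hence $\abs y^2\log R\le K\abs y$, and so $\omega\le K(\log R)^{-1}$. Now \eqref{d6} gives \eqref{d5} with the logarithmic rate for $u,v\perp\cP_{<0}$.

5. It remains to consider $u\in\cP_{<0}$. By \eqref{c4} and continuity in $v$, we have $T(u,v)=\ip{DCu}{Dv}$. By \eqref{c3}, $Cu\in\cW^1_{1-\e}$, so $DCu$ lies in $\cW^0_{-\e}$ and annihilates $Y_0$. Applying \eqref{d7} to $w=RDv$, we get
$$
R\abs{T(u,v)}=\abs{\ip{DCu}{w-y}}\le KR^{-\e}.
$$
As $T$ is Hermitian, this completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
We use downward induction on $\abs I$, starting from the compact faces. By (R) and Lemmas \ref{l.c4} and \ref{l.d2}, every $D_I$ with $\abs I\ge2$ satisfies (A), and (B) with a power rate. By the same lemmas, every $D_j$ satisfies (A), and (B) with the logarithmic rate. So Section~\ref{sec.c} applies to $M$, and Lemmas \ref{l.c4}, \ref{l.c5} and \ref{l.c6} give (i), (ii) and (iii).
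\end{proof}

\subsection{Computing the link operator}\label{sec.d3}
Let $\cH_I$ and $\bD_I$ be the limit space and the limit operator of $M_I$. The part of $\cH$ where $x_j>0$ is $L^2(\R_+)\otimes\cH_j$, and on elements supported in that region
\begin{equation}
\bD=c_j\partial_j+\bD_j .
\label{d8}
\end{equation}
To see this, regard a sequence in $\cD$ supported in $\{x_j>0\}$ as living on $M_j\times\R$, and expand it in Hermite functions of $x_j/R_n$. Since $\norm{Du}^2=\norm{\partial_ju}^2+\norm{D_ju}^2$, the tails of the expansion are uniformly small, and its coefficients define elements of $\Dom\bD_j$. So the limit space of the full cylinder is $L^2(\R)\otimes\cH_j$. By (a), formula \eqref{d8} holds on the algebraic tensor product of $C_0^\infty(\R)$ and $\Dom\bD_j$, where its right side is essentially self-adjoint. The regions $x_j>0$ cover $\{r>0\}$, so \eqref{d8} determines $B$.

Suppose that $\Ker_{L^2}D_I=0$ for all $\abs I\ge4$. Run the induction above, using \eqref{d8} and Lemma~\ref{l.c6}. For $\abs I\ge3$ we find $\cH_I'=0$, so that $\Sigma=\emptyset$, $\cH_I=\Ker_{L^2}D_I$ and $\bD_I=0$. For $\abs I=2$, the operator $\bD_I$ away from the vertex is then a direct sum of operators $c_j\partial_j$ on half-lines, so $\Sigma\subset\{\frac12\}$. In each case $0\notin\Sigma$, and there is no critical resonance. Thus (R) holds, as claimed in the introduction.

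\begin{proof}[Proof of Corollary~\ref{cr.a3}]
1. Let $\{j,k\}=\{1,2\}$. Apply \eqref{d8} and Lemma~\ref{l.c6} to $M_j$. We get
$$
\cH_j=\Ker_{L^2}D_j\oplus L^2(\R_+;\Ker D_{12}).
$$
The link operator of $M_j$ is zero, and $\cL'_{1/2}=\Lambda_j$. By \eqref{c13}, $\Ker D_{12}$ is the orthogonal sum of $\Lambda_j$ and $c_k\Lambda_j$. By \eqref{c12}, $\bD_j=0\oplus c_k\partial_k$ with the self-adjoint boundary condition $u(0)\in\Lambda_j$. As $c_j\Lambda_j=\Lambda_j$, the space $J\Lambda_j^+$ is the orthogonal complement of $\Lambda_j^+$ in $(\Ker D_{12})^+$. This justifies the definition of $U_j$.

2. Now apply \eqref{d8} to $M$. The space $\cH'$ consists of $\Ker_{L^2}D_j$-valued functions on the two half-axes and $\Ker D_{12}$-valued functions on the quadrant. The half-axes contribute to $B^+$ the zero operator on $\Ker_{L^2}A$.

In polar coordinates $(r,\varphi)$ on the quadrant, $c_1\partial_1+c_2\partial_2=\sigma(\partial_r-r^{-1}J\partial_\varphi)$. Passing to the measure $dr\,d\varphi$, we see that the rest of $B^+$ is
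$$
-J\partial_\varphi-\tfrac12\quad\text{on }[0,\pi/2],\qquad u(0)\in\Lambda_1^+,\quad u(\pi/2)\in\Lambda_2^+ .
$$
An eigenfunction with eigenvalue $\nu$ has the form $e^{(\nu+1/2)\varphi J}(a+U_1a)$, where $Ja=ia$ and $U_1^{-1}U_2a=e^{-i\pi(\nu+1/2)}a$. So the eigenvalues form the progressions $1-\theta_k/\pi+2\Z$. If $\theta_k\ne\pi$, such a progression contributes $\theta_k/\pi$ to $\eta(B^+)$. If $\theta_k=\pi$, it is symmetric and contains zero once.
\end{proof}

\end{document}
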